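\documentclass[reqno,centertags,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\bbR}{{\mathbb{R}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tht}{\theta}
\newcommand{\til}{\tilde}
\newcommand{\Le}{\mathrm{Le}}
\DeclareMathOperator{\erfc}{erfc}
\allowdisplaybreaks \numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\title[Extinction and Propagation for Non-unit Lewis Numbers]{Transition Between Extinction and Propagation of Flames with Non-unit Lewis Number}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the thermo-diffusive system
\[
T_t=T_{xx}+Yf(T),\qquad Y_t=\Le^{-1}Y_{xx}-qYf(T)
\]
on $\bbR$, started from a spark of length $2L$, with a reaction rate that switches on at an ignition temperature $\tht$. For $\Le=1$ it reduces to a scalar equation, for which the transition between quenching and propagation has been described by Kanel' and Zlato\v s. For $\Le\neq1$ there is no comparison principle. We show that whenever $q\tht\sqrt\Le<1$, each solution is quenched, burns all the fuel, or converges to the critical state $(\tht,1-q\tht\sqrt\Le)$, and that all three cases occur. When $q|\Le-1|$ is small, we prove that the transition takes place at a single length $L_0$.
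\end{abstract}

\section{Introduction}

A premixed flame in an insulated tube is commonly described by the thermo-diffusive system
\begin{equation}\label{1.1}
T_t=T_{xx}+Yf(T),\qquad Y_t=\Le^{-1}Y_{xx}-qYf(T)
\end{equation}
with $x\in\bbR$. Here $T$ is the temperature and $Y$ the fuel concentration. The {\it Lewis number} $\Le>0$ is the ratio of the thermal and molecular diffusivities, and $1/q$, with $q\in(0,1]$, is the temperature of the burnt gas. We ignite the mixture by a spark,
\begin{equation}\label{1.2}
T(0,x)=\chi_{[-L,L]}(x),\qquad Y(0,x)=1-q\chi_{[-L,L]}(x),
\end{equation}
and ask how the fate of the flame depends on $L$.

If $\Le=1$, then $qT+Y\equiv1$ and the system becomes
\begin{equation}\label{1.3}
T_t=T_{xx}+(1-qT)f(T).
\end{equation}
For Lipschitz ignition non-linearities, Kanel' \cite{K} proved that short sparks are quenched and long ones propagate. Zlato\v s \cite{Z} showed, for non-linearities that are non-decreasing near the ignition temperature, that one length $L_0$ separates these two behaviors and that the solution with $L=L_0$ converges to the ignition temperature. Sharp thresholds have since been obtained for more general data and in higher dimensions \cite{DM,MZ,P}. A bistable non-linearity with a jump had been studied by McKean and Moll \cite{MM}. All these works rely on the comparison principle.

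Real mixtures have $\Le\ne1$. Then the comparison principle is lost, since a hotter flame also uses up its fuel sooner. Traveling waves still exist \cite{BNS}, but they can lose stability through a Hopf bifurcation \cite{BLZ}, and even bounds on $T$ are a delicate matter \cite{CX,LRR}. The closest threshold result that we know of is due to Audounet, Giovangigli, and Roquejoffre \cite{AGR}. It concerns Joulin's scalar equation for the radius of a spherical flame, an asymptotic model justified in \cite{LRW}. We are not aware of a classification of the long time behavior for \eqref{1.1} itself.

We will give one for reaction rates with an ignition cut-off. That is, for some $\tht\in(0,1)$,
\begin{equation}\label{1.4}
f=0\text{ on }[0,\tht],\qquad f\text{ is Lipschitz and }0<f_-\le f\le f_+\text{ on }(\tht,\infty).
\end{equation}
This covers the truncated Arrhenius law $e^{-A/T}\chi_{\{T>\tht\}}$ and the stepwise kinetics $\chi_{\{T>\tht\}}$ of \cite{BGKS,BLZ}. We let $f_0\equiv f(\tht+)$. A {\it solution} is a pair $(T,Y)$, even in $x$ and bounded on bounded time intervals, which satisfies \eqref{1.1}/\eqref{1.2} in the sense of Duhamel's formula. Solutions always exist. Since $f$ has a jump we do not assume that they are unique, and our results apply to all of them. We denote by
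\[
R(t)\equiv\sup\{|x|\,:\,T(t,x)>\tht\}\qquad(\sup\emptyset\equiv0)
\]
the radius of the reaction zone.

Our first result lists all possible outcomes. It has no smallness assumption.

\begin{theorem}\label{T1}
Assume \eqref{1.4} and $Y_*\equiv1-q\tht\sqrt\Le>0$. Then, as $t\to\infty$, each solution of \eqref{1.1}/\eqref{1.2} does exactly one of the following.
\begin{itemize}
\item[(i)] It is {\rm quenched}: $R(t)=0$ for large $t$, and $(T,Y)\to(0,1)$ uniformly on $\bbR$.
\item[(ii)] It is {\rm critical}: $(T,Y)\to(\tht,Y_*)$ uniformly on compacts, and
\[
\sqrt t\,R(t)\to\frac{\tht}{\sqrt\pi\,f_0Y_*}.
\]
\item[(iii)] It {\rm propagates}: $\liminf R(t)/\sqrt t>0$, and $Y\to0$ uniformly on compacts. If $\Le\ge1$, then also $\liminf R(t)/t>0$ and $T\to1/q$ uniformly on compacts.
\end{itemize}
All solutions are quenched when $L$ is small, all propagate when $L$ is large, and a critical solution exists for at least one $L$.
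\end{theorem}

{\it Remark.} The hypothesis holds for all $\Le\le1$ and for $1<\Le<(q\tht)^{-2}$. This range is optimal up to its endpoint. If $q\tht\sqrt\Le>1$, then each solution with a bounded reaction zone is quenched (see Step 1 in the proof of Lemma \ref{L9}), so nothing like (ii) can occur.
\smallskip

The second result says that the transition is sharp for each $q$ when $\Le$ is close to 1, and for each $\Le$ when the heat release $1/q$ is large.

\begin{theorem}\label{T2}
Assume \eqref{1.4} and let $\Lambda>1$. There is $\eps>0$ such that if $\Le\in[\Lambda^{-1},\Lambda]$ and $q|\Le-1|\le\eps$, then $Y_*>0$ and there is $L_0>0$ such that
\begin{itemize}
\item[(i)] if $L<L_0$, then each solution is quenched;
\item[(ii)] if $L=L_0$, then the solution is unique and critical;
\item[(iii)] if $L>L_0$, then each solution has $\liminf R(t)/t>0$, and $(T,Y)\to(1/q,0)$ uniformly on compacts.
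\end{itemize}
\end{theorem}

{\it Remark.} We do not know whether the critical length is unique in the whole range of Theorem \ref{T1}, or whether the spreading is linear for every $\Le<1$. The jump of $f$ is used in an essential way, so our results do not contain those for Lipschitz $f$.
\smallskip

The heart of Theorem \ref{T1} is Lemma \ref{L8}, which says that a reaction zone that has once reached a certain fixed size never dies. For $\Le\ge1$ this follows from a comparison of the two heat kernels, a device going back to Martin and Pierre \cite{MP}. For $\Le<1$ we instead find a maximum principle for the tail integrals of the burnt fuel and the heat, taken at shifted times and positions. (Comparing integrals rather than functions is familiar from symmetrization \cite{B}.) In Theorem \ref{T2} we show that the difference of two critical solutions enters an invariant cone, in which it must grow without bound. This cone takes the place of the comparison principle and of the scaling argument in \cite{Z}.

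Section \ref{S2} collects the preliminary lemmas. Theorem \ref{T1} is proved in Section \ref{S3} and Theorem \ref{T2} in Section \ref{S4}.

\section{Preliminary Lemmas}\label{S2}

We write $d\equiv\Le^{-1}$, $\chi\equiv\chi_{[-L,L]}$, $\omega\equiv Yf(T)$, $T^-\equiv\min\{T,\tht\}$, and $G_\sigma(x)\equiv(4\pi\sigma)^{-1/2}e^{-x^2/4\sigma}$. Unless stated otherwise, constants depend only on $f$ and on a compact subset of
\[
\{(d,q)\in(0,\infty)\times[0,1]\,:\,q\tht<\sqrt d\}
\]
that contains $(d,q)$. In particular, they are uniform in $L$, in the solution, and as $q\to0$.

If we let $Y=1-qW$, then
\begin{equation}\label{2.1}
\begin{aligned}
T(t)&=G_t*\chi+\int_0^tG_{t-s}*\omega(s)\,ds,\\
W(t)&=G_{dt}*\chi+\int_0^tG_{d(t-s)}*\omega(s)\,ds.
\end{aligned}
\end{equation}
Since $Y$ solves a linear equation with the potential $-qf(T)$, we have $0\le Y\le1$ and $0\le\omega\le f_+$. So $\int T(t)\,dx=\int W(t)\,dx$ is non-decreasing in $t$, and comparing the kernels gives
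\begin{equation}\label{2.2}
W\le T/\sqrt d\ \text{ if }d\le1,\qquad T\le\sqrt d\,W\le\sqrt d/q\ \text{ if }d\ge1.
\end{equation}

By parabolic regularity, families of solutions are locally precompact for $t>0$, together with their $x$-derivatives. Their limits are solutions. Indeed, the limiting source equals $Yf(T)$ off the set $\{T=\tht\}$, and it vanishes a.e.\ on this set because $T_t=T_{xx}=0$ a.e.\ there. The same argument, applied with the Lipschitz rates
\[
f_\eps(T)\equiv f(T)\min\{1,(T-\tht)_+/\eps\},
\]
yields existence of solutions.

From \eqref{2.1} we have $0\le T-G_t*\chi\le f_+t$ and $|T_x-(G_t*\chi)_x|\le C\sqrt t$. Using the first bound on consecutive time intervals of length $\tht/2f_+$, we find that $|R(t)-L|\le C(t_1)$ for $t\le t_1$. Hence $T$ and $W$ have Gaussian decay in $x$. The two bounds also give $A,c>0$ and $\delta>0$ (depending on a lower bound for $L$) such that for $t\le\delta$,
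\begin{equation}\label{2.3}
\begin{aligned}
T&\ge\tht+c&&\text{on }[0,L-A\sqrt t],\\
T_x&\le-c/\sqrt t&&\text{on }[L-A\sqrt t,L+A\sqrt t],\\
T&\le\tht-c\ \text{ and }\ T_x<0&&\text{on }[L+A\sqrt t,\infty).
\end{aligned}
\end{equation}
The last inequality holds because all the sources in \eqref{2.1} lie to the left of that interval.

\begin{lemma}\label{L3}
The following hold for $t>0$.
\begin{itemize}
\item[(i)] $T^-(t,\cdot)$ is non-increasing in $|x|$, and $T(t,x)>\tht$ for $|x|<R(t)$.
\item[(ii)] If $T(t,x)\ge\tht$, then $\limsup_{s\uparrow t}R(s)\ge|x|$.
\item[(iii)] If $T(t,0)<\tht$ for some $t$, then the solution is quenched. Otherwise
\begin{equation}\label{2.4}
T(t,x)\ge\tht\erfc\big(|x|/2\sqrt t\big)\ge\tht-\tht|x|/\sqrt{\pi t}.
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
(i) By \eqref{2.3} we may take $t>\delta$. Let $x_0\ge0$ and $T(t,x_0)<\tht'\le\tht$. Since $T$ is supercaloric, a backward Brownian motion from $(t,x_0)$ stays in $\{T<\tht'\}$ until time $\delta$ with positive probability. Using evenness, we get a continuous $\gamma:[\delta,t]\to[0,\infty)$ with $\gamma(t)=x_0$ and $T(s,\gamma(s))<\tht'$. At time $\delta$ we have $T<\tht'$ to the right of $\gamma$. In that region $T$ is caloric until it first reaches $\tht'$, so by the strong maximum principle it never does. This proves the monotonicity.

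If $T(t,x_1)>\tht$, it follows that $T(s,x)\ge\tht$ for $|x|\le|x_1|$ and $s$ near $t$. The strong maximum principle makes this inequality strict.

(ii) It suffices to consider the largest such $x$. If the claim fails, then $T$ is caloric and at most $\tht$ in a backward neighborhood of $(t,x)$. But then $T(t,\cdot)\equiv\tht$ near $x$, contradicting maximality of $x$.

(iii) If $T(t,0)<\tht$, then $\sup T(t,\cdot)<\tht$ by (i), and $\omega=0$ from then on. Otherwise we compare $T$ on $\bbR^+$ with the caloric function $\tht\erfc(x/2\sqrt t)$.
\end{proof}

The next lemma is where the jump of $f$ enters. It produces a definite excess of temperature in any sufficiently wide reaction zone that contains fuel.

\begin{lemma}\label{L4}
Let $I$ be a closed interval of length $2r$, let $\sigma_0\in(0,r^2]$, and let $J>0$. Assume that $T(t,\cdot)>\tht$ on $I$, and that $\omega\ge J$ at those points of $[t,t+\sigma_0]\times I$ where $\tht<T\le\tht+J\sigma_0$. Define
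\[
\phi_1(\sigma)\equiv G_\sigma*(T^-(t)-\tht),\qquad\phi_2(\sigma)\equiv J\int_0^{\min\{\sigma,\sigma_0\}}G_{\sigma-s}*\chi_I\,ds.
\]
If $\phi_1\ge-J\sigma/8$ on $(0,\sigma_0]\times I$, then $\phi_1+\phi_2\ge J\sigma/8$ there, and
\[
T(t+\sigma)\ge\tht+\phi_1(\sigma)+\phi_2(\sigma)\qquad\text{on $\bbR$ for all }\sigma>0.
\]
\end{lemma}

\begin{proof}
We have $\phi_2\ge J\sigma/4$ on $(0,\sigma_0]\times I$, and $\phi_1+\phi_2\le J\sigma_0$ everywhere. So $(\tht+\phi_1+\phi_2-T)_+$ is subcaloric, and hence zero, for as long as $T>\tht$ on $I$. Consequently $T$ cannot reach $\tht$ on $I$ by time $t+\sigma_0$. After that time $\phi_1+\phi_2$ is caloric.
\end{proof}

We will usually check the hypothesis on $\phi_1$ by means of
\begin{equation}\label{2.5}
\phi_1(\sigma,x)\ge-\tht e^{-(R(t)-|x|)^2/4\sigma}\qquad\text{for }|x|\le R(t).
\end{equation}

\begin{lemma}\label{L5}
For any $\eta,J>0$ there are $X,\tau_1$ such that the following holds. Assume $R(t)\ge j\ge X$, and that $\omega\ge J$ at those points of $[t,t+\tau_1]\times[j-X,\infty)$ where $\tht<T\le\tht+2\eta$. Then $R>j-X$ on $[t,t+\tau_1]$, and $R(t+\tau_1)>j+1$.
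\end{lemma}

\begin{proof}
Let $\sigma_0\equiv\min\{1,2\eta/J\}$ and $\alpha\equiv\tht+J\sigma_0/8$. Take a Lipschitz $g$ with $0<g\le J$ on $(\tht,\tht+2\eta)$ and $g=0$ elsewhere. By Kanel's theorem \cite{K}, there is $r\ge1$ such that the solution of
\[
S_t=S_{xx}+g(S),\qquad S(0)=\alpha\chi_{[-r,r]},
\]
converges to $\tht+2\eta$ uniformly on compacts. We have $S(\sigma,0)>\tht$ for all $\sigma$, because otherwise $S$ would be quenched.

If $D$ is large and $X\ge D+2r$, then \eqref{2.5} lets us apply Lemma \ref{L4} with $I=[j-D-2r,j-D]$. So $T>\tht$ on $[t,t+\sigma_0]\times I$ and $T(t+\sigma_0)\ge\alpha\chi_I$.

Pick $\tau_1$ with $S(\tau_1-\sigma_0,D+r+1)>\tht$. If $X$ is large, then this inequality, as well as $S(\sigma,0)>\tht$ for $\sigma\le\tau_1-\sigma_0$, remains true for the solution of the Dirichlet problem on $(D+r-X,\infty)$. After a translation, $T$ is a supersolution of that problem, and the claims follow.
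\end{proof}

\begin{lemma}\label{L6}
If $\liminf R(t)/t>0$, then $(T,Y)\to(1/q,0)$ uniformly on compacts.
\end{lemma}

\begin{proof}
Constants here depend on the solution. For large $t$ we have $Y_t\le dY_{xx}-qf_-Y$ on $|x|<ct$, and so $Y\le Ce^{-c't}$ on $|x|\le ct/2$. Let $s\equiv t^{3/4}$ and let $x$ be bounded. Then $G_{t-s}*W(s)(x)\to1/q$ as $t\to\infty$, and the sources at times in $[s,t]$ contribute $o(1)$ to $T(t,x)$. Hence
\begin{align*}
T(t,x)&=o(1)+\int_0^s\!\!\int G_{t-r}(x-y)\,\omega(r,y)\,dy\,dr,\\
1/q&=o(1)+\int_0^s\!\!\int G_{t-s+d(s-r)}(x-y)\,\omega(r,y)\,dy\,dr.
\end{align*}
The ratio of the two kernels tends to 1 uniformly for $|y|\le t^{9/16}$, and the remaining $y$ contribute $o(1)$.
\end{proof}

Next we show that fuel is burnt well inside the reaction zone. Let $\kappa\equiv\frac12(1+\tht)$.

\begin{lemma}\label{L7}
There are $\tau,D$ such that if $t\ge\frac12$, $y\ge0$, and $R(t)\ge y+D-1$, then $W(t+\tau,y)\ge\kappa$. Moreover, either $W(\cdot,y)\ge\kappa$ on all of $[t,t+\tau]$, or $R\ge y-D$ on all of $[t,t+\tau]$.
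\end{lemma}

\begin{proof}
Let $\lambda\equiv\frac12(1-\kappa)$. Choose $\tau>1$ and $\ell$ so that each non-negative supersolution of $\Phi_t=d\Phi_{xx}+f_-(1-\Phi)$ on $[1,\tau]\times[-\ell,\ell]$ has $\Phi(\tau,0)\ge\kappa$, and so that $\int_{|x|>\ell}G_{d\tau}\le\lambda$.

If $Y(t,\cdot)\le\lambda$ on $[y-\ell,y+\ell]$, then $Y(\cdot,y)\le2\lambda$ on $[t,t+\tau]$. So $W(\cdot,y)\ge\kappa/q\ge\kappa$ there.

Otherwise $Y(t,y')>\lambda$ for some $y'\in[y-\ell,y+\ell]$. Since $Y$ is uniformly H\"older continuous for $t\ge\frac12$, we have $Y\ge\lambda/2$ on $[t,t+r^2]\times I$, with $I\equiv[y'-r,y'+r]$ and a constant $r\in(0,1]$. If $D$ is large, then Lemma \ref{L4} with $J=\lambda f_-/2$ and \eqref{2.5} give $T>\tht$ on $[t,t+r^2]\times I$ and on $[t+r^2,t+\tau]\times[y-\ell,y+\ell]$. So $R\ge y-D$ on $[t,t+\tau]$. On the second rectangle $\omega\ge f_-(1-qW)\ge f_-(1-W)$, and hence $W(t+\tau,y)\ge\kappa$.
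\end{proof}

We now come to the main lemma.

\begin{lemma}\label{L8}
There are $R_1,\tau_0$ such that if $R(t_1)\ge R_1$ for some $t_1\ge\tau_0$, then $T(t,0)>\tht$ for all $t\ge t_1$ and Theorem \ref{T1}(iii) holds.
\end{lemma}

\begin{proof}
First let $d\le1$. By \eqref{2.2} we have $\omega\ge(1-qT/\sqrt d)f(T)$. Since $q\tht<\sqrt d$, there are $\eta,J>0$ such that $\omega\ge J$ wherever $\tht<T\le\tht+2\eta$. The claims follow from a repeated use of Lemma \ref{L5}, and from Lemma \ref{L6}.

Now let $d>1$. With $\tau,D$ from Lemma \ref{L7}, let $\tau_0\equiv\tau+2$ and $c_0\equiv\frac12(\kappa-\tht)$. For $t\ge1$ and $x\ge D$ define
\[
Z(t,x)\equiv\int_{x-D}^\infty W(t+\tau,y)\,dy-\int_x^\infty T^-(t,y)\,dy.
\]

{\it Step 1: A maximum principle for $Z$.} Where $T(t,x)\ge\tht$, Lemmas \ref{L3}(ii) and \ref{L7} give
\begin{equation}\label{2.6}
Z_x=\tht-W(t+\tau,x-D)\le-2c_0.
\end{equation}
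Where $T(t,x)<\tht$, the function $T$ is caloric and non-increasing on $[x,\infty)$, and so
\begin{equation}\label{2.7}
Z_t-dZ_{xx}=\int_{x-D}^\infty\omega(t+\tau,y)\,dy-(d-1)T_x\ge0.
\end{equation}
Suppose that $\underline Z_t=d\underline Z_{xx}$ and $-c_0\le\underline Z_x\le0$. By \eqref{2.6}, $(Z-\underline Z)(t,\cdot)$ has no minimum at a point $x\ge D$ where $T\ge\tht$. By \eqref{2.7}, $Z-\underline Z$ is a supersolution elsewhere. Hence $Z\ge\underline Z$ persists in time, provided it holds as $x\to\infty$, and at $x=D$ whenever $T(t,D)<\tht$.

We have $Z(t,D)\ge0$, because $\int W(t+\tau)\ge\int T(t)$. Convolution with $G_\sigma$ changes the tail integrals of a function $g$ by at most $C\sqrt\sigma\|g\|_\infty$. So \eqref{2.1} also gives $Z(1,\cdot)\ge-C_0$ for a constant $C_0$. Taking $\underline Z\equiv-C_0$, we get
\begin{equation}\label{2.8}
Z\ge-C_0.
\end{equation}

Let $R_1>4D$, and let $t^*\in(t_1,\infty]$ be the first time after $t_1$ at which $T(t^*,D)\le\tht$. By \eqref{2.6} and \eqref{2.8} we have $Z(t_1,x)\ge c_0(R_1-x)_+-C_0$. Taking $\underline Z\equiv c_0G_{d(t-t_1)}*(R_1-\cdot)_+-C_0$ now gives
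\begin{equation}\label{2.9}
Z(t,D)\ge c_0\max\{R_1-D,\,c\sqrt{t-t_1}\}-C_0\qquad\text{for }t_1\le t\le t^*.
\end{equation}

{\it Step 2: The excess heat.} Let $\Phi$ be a smooth concave approximation of $\min\{\cdot,\tht\}$, with $0\le\Phi'\le1$ and $\Phi'=0$ on $[\tht,\infty)$. Then $\Phi'(T)\omega=0$. Since $T$ is monotone where $T<\tht$, for $x\ge0$ we have
\[
\frac d{dt}\int_x^\infty\Phi(T)\,dy=-\Phi'(T)T_x(t,x)-\int_x^\infty\Phi''(T)T_y^2\,dy\le2\|T_x(t)\|_\infty.
\]
Define
\[
E(t)\equiv\int_0^\infty(T-\tht)_+\,dx=\int_0^\infty(W-T^-)\,dx.
\]
It follows that for $x\ge D$ and $t\ge\tau_0$,
\begin{equation}\label{2.10}
E(t)\ge\int_0^{x-D}W(t,y)\,dy+Z(t-\tau,x)-\tht x-2\tau\sup_{s\in[t-\tau,t]}\|T_x(s)\|_\infty.
\end{equation}

{\it Step 3: $t^*=\infty$ when $R_1$ is large.} Assume $t^*<\infty$, so that $T(t^*,x)\le\tht$ for $|x|\ge D$. Let $s\in[t^*-\tau-1,t^*]$ and $\sigma\equiv t^*-s+1$. Then $G_\sigma*T(s-1)\le\tht$ for $|x|\ge D$. We also have $G_1\le CG_\sigma$, and
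\[
G_1(x-y)\le C[G_\sigma(D-y)+G_\sigma(D+y)]\qquad\text{for }|x|\le D.
\]
Therefore $T(s)\le G_1*T(s-1)+f_+\le C$. This gives $E(t^*)\le C$, and bounds the last term in \eqref{2.10} for $t=t^*$. These constants do not depend on $R_1$.

If $t^*\ge t_1+\tau$, then \eqref{2.10} with $x=D$ and \eqref{2.9} yield $E(t^*)\ge c_0R_1-C$.

If $t^*<t_1+\tau$, we apply Lemma \ref{L7} at time $t_1$ with $y\in[3D,R_1-D]$. Its second alternative is impossible because $R(t^*)\le D$, and so $W(t^*,y)\ge\kappa$. Then \eqref{2.10} with $x=R_1$ and \eqref{2.8} yield $E(t^*)\ge(\kappa-\tht)R_1-C$.

In both cases we get a contradiction if $R_1$ is large. Thus $t^*=\infty$, and in particular $T(t,0)>\tht$ for $t\ge t_1$.

Finally, $T$ and $T_x$ are bounded for $t\ge1$ by \eqref{2.2}, with bounds depending on $q$. So \eqref{2.9} and \eqref{2.10} give $E(t)\ge c\sqrt t$ for large $t$. Since $E\le R\sqrt d/q$, we have $\liminf R(t)/\sqrt t>0$. Then $Y\to0$ on compacts, because $Y_t\le dY_{xx}-qf_-Y$ for $|x|<R(t)$.
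\end{proof}

\section{Proof of Theorem \ref{T1}}\label{S3}

We have $T(t,0)\le L/\sqrt{\pi t}+f_+t$. So all solutions are quenched when $L$ is small, by Lemma \ref{L3}(iii). We also have $R(\tau_0)\ge L-C$. So all solutions propagate when $L$ is large, by Lemma \ref{L8}.

Consider a solution that is not quenched and does not propagate. Then \eqref{2.4} holds and $R<R_1$ on $[\tau_0,\infty)$. Hence there are constants $c,R_2$ with $c\le L\le R_2$ and $R(t)\le R_2$ for all $t$. Comparison on $[-R_2,R_2]$ gives $T\le1+f_+R_2^2/2$. The following lemma shows that such a solution is critical. Let
\[
\rho(t)\equiv\frac\tht{f_0Y_*\sqrt{\pi t}},\qquad
\bar V(y)\equiv\begin{cases}\frac12(1-y^2)&|y|\le1,\\1-|y|&|y|>1.\end{cases}
\]

\begin{lemma}\label{L9}
Uniformly over all such solutions, the following hold as $t\to\infty$. We have $(T,Y)\to(\tht,Y_*)$ on compacts and $R(t)/\rho(t)\to1$. Moreover, with $\rho=\rho(t)$,
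\[
V^t(\sigma,y)\equiv\frac{T(t+\rho^2\sigma,\rho y)-\tht}{f_0Y_*\rho^2}\to\bar V(y)
\]
uniformly on compacts, together with the derivative in $y$.
\end{lemma}

\begin{proof}
{\it Step 1: The limits of $T$ and $Y$.} Duhamel's formula and \eqref{2.4} give
\[
\tht\ge T(t+2,R_2)\ge\tht-\frac C{\sqrt t}+c\int_t^{t+1}\!\!\int\omega,
\]
so that $\int_t^{t+1}\!\int\omega\le C/\sqrt t$. Comparison with the Dirichlet problem on $[-R_2,R_2]$ now shows that $\sup(T-\tht)_+\to0$. With \eqref{2.4}, this gives $T\to\tht$ on compacts.

For bounded $z$ and $\sigma\ge1$ we have
\[
|G_{d\sigma}(z)-G_\sigma(z)/\sqrt d|\le C\sigma^{-3/2}.
\]
So \eqref{2.1} gives $W-T/\sqrt d\to0$ on compacts, that is, $Y\to1-q\tht/\sqrt d$. This step has used only that $R$ is bounded and the solution is not quenched. Since $Y\ge0$, it proves the remark after Theorem \ref{T1} as well.

{\it Step 2: $R(t)\le C/\sqrt t$.} For large $t$ we have $\omega\ge J\equiv f_-Y_*/2$ wherever $T>\tht$. Suppose that $R(t)\ge2r$ with $r\ge A/\sqrt t$, and consider Lemma \ref{L4} with $I=[-r,r]$ and $\sigma_0=r^2$. By \eqref{2.4},
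\[
T^-(t,x)-\tht\ge-Ct^{-1/2}|x|\chi_{\{|x|\ge2r\}}.
\]
So $\phi_1\ge-C\sigma/(r\sqrt t)$ on $(0,r^2]\times I$, and the lemma applies if $A$ is large. For $|x|\le4r$ we have $\phi_1(r^2,x)\ge-Cr/\sqrt t$ and $\phi_2(r^2,x)\ge cr^2$. Hence $R(t+r^2)\ge4r$ if $A$ is large. Iterating this contradicts $R\le R_2$.

{\it Step 3: Bounds on $V^t$.} Let $h\equiv T-\tht\erfc(|x|/2\sqrt t)$, which is non-negative. We have $T\le\tht\erfc((x-R_2)/2\sqrt t)$ for $x\ge R_2$. Together with \eqref{2.4}, this gives $h\le C/\sqrt t$ for $x\ge R(t)$.

Fix a large $t$, and let $r\equiv C/\sqrt t$ be an upper bound for $R$ on $[t/2,t]$. Then $h$ is caloric on $[t/2,t]\times(r,\infty)$. It is at most $C/t$ at $x=r$, and at most $C/\sqrt t$ at time $t/2$. Therefore $h(t,x)\le C(1+x)/t$ for $x\ge r$. Comparison on $[t/2,t]\times[-r,r]$ gives $h(t,x)\le C/t$ for $|x|\le r$ as well.

It follows that the functions $V^t$ are precompact. Each limit $V$, along any sequence of solutions and times $t\to\infty$, is even and satisfies
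\[
V_\sigma=V_{yy}+\chi_{\{V>0\}},\qquad0\le V+|y|\le C\qquad\text{on }\bbR^2.
\]

{\it Step 4: $V=\bar V$.} The function $V+y$ is bounded and caloric for large $y$ and all $\sigma$. So $V_y+1=O(y^{-1})$ and $V_\sigma=O(y^{-2})$ as $y\to\infty$. Hence
\[
\mathcal E(\sigma)\equiv V(\sigma,0)+\int_0^\infty\Big[\tfrac12(V_y+1)^2-V_+\Big]dy
\]
is bounded, and integration by parts gives $\mathcal E'=-\int_0^\infty V_\sigma^2\,dy$. Thus all limits of $V$ as $\sigma\to\pm\infty$ are stationary. The only even stationary solution with slope $-1$ at $+\infty$ is $\bar V$. So $\mathcal E$ has the same limit at $\pm\infty$, which forces $V_\sigma\equiv0$ and $V=\bar V$. Together with Step 2, this also gives $R/\rho\to1$.
\end{proof}

It remains to find a critical solution. We prove a little more, for use in the next section.

\begin{lemma}\label{L10}
If some solution with $L=L_1$ is quenched, then there is a critical solution with $L\ge L_1$. If some solution with $L=L_1$ propagates, then there is a critical solution with $L\le L_1$.
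\end{lemma}

\begin{proof}
Let $T^1$ be the temperature of the given solution, and let $k_\eps\equiv(f-f_\eps)(T^1)$. Then $0\le k_\eps\le f_+$, and $k_\eps\to0$ pointwise as $\eps\to0$. Replace $f(T)$ in \eqref{1.1} by $f_\eps(T)+k_\eps(t,x)$. The new problem has a unique solution, which depends continuously on $L$ and equals the given one when $L=L_1$. Its limits as $\eps\to0$ solve \eqref{1.1}.

In the first case take a large $L_2>L_1$, and in the second a small $L_2<L_1$. For each large $n$ and all small $\eps$, the values of $T(n,0)-\tht$ for $L_1$ and $L_2$ have opposite signs. By the intermediate value theorem and $\eps\to0$, we obtain a solution of \eqref{1.1} with $L$ between $L_1$ and $L_2$ and with $T(n,0)=\tht$. By Lemmas \ref{L3}(iii) and \ref{L8}, it has $T(t,0)\ge\tht$ on $[0,n]$ and $R<R_1$ on $[\tau_0,n]$. A limit of these solutions as $n\to\infty$ is not quenched and has bounded $R$. It is therefore critical.
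\end{proof}

This completes the proof of Theorem \ref{T1}.

\section{Proof of Theorem \ref{T2}}\label{S4}

For small $\eps$, the parameters in Theorem \ref{T2} lie in a fixed compact subset of $\{q\tht<\sqrt d\}$. So the constants of the previous sections are uniform. Our main task is to prove the following.
\smallskip

{\bf Claim.} {\it If $\eps$ is small, then critical solutions exist for only one $L$, and the solution for this $L$ is unique.}
\smallskip

Assume that the claim fails along a sequence $(d_n,q_n)$ with $q_n|d_n-1|\to0$. We omit the index $n$ and pass to subsequences freely. By \eqref{2.1}, $q(W-T)\to0$ uniformly on bounded time intervals. So the temperatures of any sequence of critical solutions converge to a solution $S$ of \eqref{1.3}, with some $q\in[0,1]$. It is bounded, has a bounded reaction zone, and satisfies $S(t,0)\ge\tht$. We first show that $S$ crosses the level $\tht$ transversally.

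\begin{lemma}\label{L11}
For $t>0$ we have $S(t,0)>\tht$, and $S_x(t,x)<0$ for $x>0$.
\end{lemma}

\begin{proof}
Write $(1-qS)f(S)=J\chi_{\{S>\tht\}}+g(S)$, with $J>0$ and $g$ Lipschitz on the range of $S$, with constant $K$. By Lemma \ref{L3}(i), $p\equiv-S_x$ satisfies
\[
p_t=p_{xx}+g'(S)p+J\delta_{R(t)}\ \text{ on }\bbR^+,\qquad p(t,0)=0,\qquad p(0)=\delta_L.
\]
Hence
\begin{equation}\label{4.1}
p\ge e^{-Kt}[G_t(x-L)-G_t(x+L)]>0.
\end{equation}

Assume that $t_0$ is the first time with $S(t_0,0)=\tht$. Then $S$ is caloric near each point $(t_0,x)$ with $x>0$. Since $S_x(t_0,0)=0$, there is $r>0$ with $S_t(t_0,r)=S_{xx}(t_0,r)<0$.

For small $h>0$, let $D(t,x)\equiv S(t+h,x)-S(t,x)$. This function solves $D_t=D_{xx}+aD$ for $t<t_0$, where $a$ is bounded except for the term $J/|D|$ between $\pm R(t)$ and $\pm R(t+h)$. By \eqref{2.3} and \eqref{4.1}, we have $|D|\ge c|R(t+h)-R(t)|$ on that set, locally uniformly in $t\in[0,t_0)$. So $\|a(t)\|_1$ is locally bounded on $[0,t_0)$. Approximating $a$ by smooth potentials, we see that $D$ obeys the maximum principle, and that its number of sign changes does not increase \cite{A}.

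The function $D(0,\cdot)=S(h,\cdot)-\chi$ changes sign at most four times. The function $D(t_0-h,\cdot)$ is negative at $0$ and $\pm r$. It is positive for large $|x|$, because the sources in \eqref{2.1} lie in a bounded interval. Hence $D(t_0-h,\cdot)\le0$ on $[-r,r]$, as otherwise it would change sign six times. Since $D(t,\pm r)<0$ for $t\in[t_0-h,t_0]$, the maximum principle gives $D(t_0,0)\le0$.

Thus $S(t_0+h,\cdot)\le\tht$ for all small $h$. Then $S$ is caloric just after $t_0$, and $S(t,0)$ drops below $\tht$. This is a contradiction.
\end{proof}

Lemma \ref{L11}, the convergence of $T$ and $T_x$, and \eqref{2.3} show the following. For each $t_1$ and all large $n$, our critical solutions satisfy
\begin{equation}\label{4.2}
|T(t,x)-\tht|\ge c(t_1)\min\big\{1,\big||x|-R(t)\big|\big\}\qquad\text{for }0<t\le t_1,
\end{equation}
with $c(t_1)$ independent of $n$. By Lemma \ref{L9}, the crossing is transversal for all $t$ beyond a fixed time. So for each fixed large $n$, an inequality of this form holds on every bounded time interval.

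Let $(\til T,\til Y)$ be any solution with the same $L$ as a critical one. If exactly one of $T,\til T$ exceeds $\tht$ at a point, then $|T-\tht|\le\|\til T-T\|_\infty$ there. So \eqref{4.2} gives
\[
\|\til\omega-\omega\|_1\le C(t_1)\big(\|\til T-T\|_\infty+\|\til W-W\|_\infty\big).
\]
By \eqref{2.1} and Gronwall's inequality, the two solutions coincide.

We may therefore assume that for each $n$ we have two critical solutions, with $L<\til L$. Let
\[
u\equiv\frac{\til T-T}{\til L-L},\qquad w\equiv\frac{\til W-W}{\til L-L}.
\]
Then $u(0)=w(0)\ge0$ has integral 2, and
\begin{equation}\label{4.3}
u_t-u_{xx}=w_t-dw_{xx}=(\beta+b)u-qf(T)(w-u).
\end{equation}
Here $b$ is bounded by a constant and vanishes for $|x|>\max\{R,\til R\}$. The measure $\beta(t)\ge0$ comes from the jump of $f$. It has density $f_0\til Y/|\til T-T|$ between $\pm R(t)$ and $\pm\til R(t)$. When $R(t)=\til R(t)$, we put
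\[
\beta(t)\equiv f_0\til Y|T_x|^{-1}(\delta_R+\delta_{-R}),
\]
which is allowed since $u=0$ at those points.

Between $R$ and $\til R$ we have $|\til T-T|=|\til T-\tht|+|T-\tht|$. So by \eqref{4.2}, the mass of $\beta(t)$ is at most $C(t_1)$ for $t\le t_1$. By Lemma \ref{L9}, as $t\to\infty$ and uniformly in $n$,
\begin{equation}\label{4.4}
\beta(t)\text{ consists of masses }\frac{1+o(1)}{\rho(t)}\text{ within }o(\rho(t))\text{ of }\pm\rho(t).
\end{equation}
We will show that $u$ is unbounded for large $n$, which is impossible because $T$ and $\til T$ are bounded.

{\it Step 1: Bounded times.} Let $v\ge0$ solve $v_t=v_{xx}+(\beta+b)v$ with $v(0)=u(0)$. For $t\le t_1$, Duhamel's formula and Gronwall's inequality give $\|u\|_\infty+\|w\|_\infty\le C(t_1)/\sqrt t$. Since $\|G_{d\sigma}-G_\sigma\|_\infty\le C|d-1|/\sqrt\sigma$, we then get $\|w-u\|_\infty\le C(t_1)|d-1|/\sqrt t$. Applying Gronwall's inequality to $u-v$, we find that
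\begin{equation}\label{4.5}
\sup_{1\le t\le t_1}\big(\|u-v\|_\infty+q\|w-u\|_\infty\big)\le C(t_1)\,q|d-1|\to0\qquad\text{as }n\to\infty.
\end{equation}

Next we bound $v(t,0)$ from below, using the Feynman--Kac formula (after mollifying $\beta$) and Jensen's inequality. Consider a Brownian bridge from $(0,z)$, with $|z|\le R_2$, to $(t,0)$. Its density at time $s$ is at most $C/\sqrt{\min\{s,t-s\}}$. For $s\in[t/3,2t/3]$ and $t\ge1$, it is at least $c/\sqrt t$ on $[-1,1]$. By \eqref{4.4} and $R,\til R\le C/\sqrt s$, the expected integral of $\beta$ along the bridge is at least $ct$ for large $t$, while that of $|b|$ is at most $C\log t$. So for large $t$, uniformly in $n$,
\begin{equation}\label{4.6}
v(t,0)\ge ct^{-C}e^{ct}.
\end{equation}

{\it Step 2: An invariant cone.} Let $M(t)\equiv\sup_{1\le s\le t}\|u(s)\|_\infty$, and consider the conditions
\begin{equation}\label{4.7}
\max_{|x|\le2\rho(t)}u(t,x)\ge\tfrac12M(t),\quad u(t,\cdot)\ge-\eps_0M(t),\quad\sup_{1\le s\le t}q\|w(s)\|_\infty\le BM(t).
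\end{equation}
We will find $\eps_0>0$, $B\ge2$, $\sigma_1$, and $t_*$, independent of $n$, with the following property. If \eqref{4.7} holds at a time $t\ge t_*$, then it holds at $t'\equiv t+\sigma_1\rho(t)^2$, and $M(t')\ge2M(t)$.

With $\rho=\rho(t)$, let $U(\sigma,y)\equiv u(t+\rho^2\sigma,\rho y)/M(t)$, and define $\mathcal W$ from $w$ in the same way. In these variables, \eqref{4.3} and \eqref{4.4} become
\[
U_\sigma-U_{yy}=\mathcal W_\sigma-d\mathcal W_{yy}=\mu U+O\big(\rho^2(|U|+q|\mathcal W|)\big)\chi_{[-2,2]},
\]
where $\mu(\sigma)\to\delta_1+\delta_{-1}$ weakly as $t\to\infty$, uniformly for bounded $\sigma$.

The operator $H\equiv\partial_y^2+\delta_1+\delta_{-1}$ has a simple, isolated principal eigenvalue $k^2>0$, with $k(1+\tanh k)=1$. Its eigenfunction $\varphi$, normalized in $L^2$, is a multiple of $\cosh(ky)$ for $|y|\le1$ and of $e^{-k|y|}$ for $|y|\ge1$. So $\max\varphi=\varphi(1)$. As $\sigma\to\infty$,
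\[
e^{-k^2\sigma}e^{\sigma H}U_0\to\Big(\int U_0\varphi\Big)\varphi
\]
uniformly on $\bbR$ and in $\|U_0\|_\infty\le1$.

For $\sigma\in[-1,0]$ we have $|U|\le1$ and $q|\mathcal W|\le B$. So once $t_*$ is large (depending on $B$), $U(0,\cdot)$ is H\"older continuous with a universal constant. By \eqref{4.7}, it is at least $\frac12$ somewhere in $[-2,2]$, and at least $-\eps_0$ everywhere. We fix $\eps_0$ so small that this forces
\[
a\equiv\int U(0,y)\varphi(y)\,dy\ge c_1
\]
for a universal $c_1>0$.

On $[0,\sigma_1]$, Gronwall's inequality bounds $U$ and $q\mathcal W$, and so $U$ is uniformly H\"older continuous. Hence $U(\sigma)-e^{\sigma H}U(0)\to0$ uniformly on $[0,\sigma_1]\times\bbR$ as $t\to\infty$. Let $m\equiv ae^{k^2\sigma_1}\varphi(1)$. If $\sigma_1$ and then $t_*$ are large, we find that $m\ge3$, that $M(t')/M(t)\in[0.9m,1.1m]$, and that the first two conditions in \eqref{4.7} hold at $t'$.

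Moreover, $\|U(\sigma)\|_\infty\le Ce^{k^2\sigma}$ on $[0,\sigma_1]$. So Duhamel's formula gives $q\|\mathcal W(\sigma)\|_\infty\le B+C_1m$ there, with $C_1$ independent of $B$ and $\sigma_1$. If we take $B\equiv2C_1+2$, then $B+C_1m\le0.9mB$. This is the third condition at $t'$.

{\it Step 3: Entering the cone.} Increase $t_*$ so that $T,\til T<\tht$ for $t\ge t_*$ and $|x|\ge2\rho(t)$. By \eqref{4.5} and \eqref{4.6}, we can fix $t_1>t_*$ such that $M(t_1)>M(t_*)+1$ for all large $n$. Since $v\ge0$, \eqref{4.5} also gives $u\ge-o(1)$ on $[1,t_1]$. So $M(t_1)=u(t_0,x_0)$ for some $t_0\in(t_*,t_1]$ and $x_0\in\bbR$.

The function $u$ is caloric for $t\ge t_*$ and $|x|>2\rho(t)$, and it tends to 0 as $|x|\to\infty$. So $|x_0|\le2\rho(t_0)$ by the strong maximum principle. Together with \eqref{4.5}, this shows that \eqref{4.7} holds at $t_0$ when $n$ is large. By Step 2, $M$ then doubles infinitely many times. This contradiction proves the Claim.
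\smallskip

Let $L_0$ be the unique critical length. By Lemma \ref{L10}, no solution with $L>L_0$ is quenched, and none with $L<L_0$ propagates. In view of Theorem \ref{T1} and Lemma \ref{L6}, it only remains to show that a propagating solution has $\liminf R(t)/t>0$ when $d>1$ and $\eps$ is small.

Let $\eta\equiv\frac14(1-\tht)$ and $J\equiv\eta f_-$, and take $X,\tau_1$ from Lemma \ref{L5}. Wherever $q(W-T)\le\eta$ and $\tht<T\le\tht+2\eta$, we have $Y\ge\eta$, and so $\omega\ge J$. Let $j_0\equiv\lceil X\rceil$ and $s_j\equiv\inf\{t:R(t)>j\}<\infty$. We show by induction on $j\ge j_0$ that
\begin{equation}\label{4.8}
s_{j+1}\le s_j+\tau_1\qquad\text{and}\qquad R>j-X\text{ on }(s_j,s_j+\tau_1].
\end{equation}
By Lemma \ref{L5}, it suffices to prove that $q(W-T)\le\eta$ on $[s_j,s_j+\tau_1+1]\times[j-X,\infty)$.

Since $|G_{d\sigma}-G_\sigma|\le C|d-1|G_{2\Lambda\sigma}$, we have
\[
q|W-T|(t,x)\le Cq|d-1|\Big(1+\int_0^t\!\!\int G_{2\Lambda(t-s)}(x-y)\,\omega(s,y)\,dy\,ds\Big).
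\]
We split the integral into three parts.
\begin{itemize}
\item The times $s\ge s_j$ contribute at most $f_+(\tau_1+1)$.
\item For $s\in[s_{j_0},s_j)$, the induction hypothesis gives $R(s)\le j+1-(s_j-s)/\tau_1$. So these times contribute at most a constant, by the Gaussian decay of $G$.
\item For $s<s_{j_0}$ we have $R(s)\le j_0$. So $T\le C$ up to time $s_{j_0}$, and $G_{2\Lambda(t-s)}(x-y)\le CG_{s_{j_0}-s}(y)$ on the support of $\omega$ when $s\le s_{j_0}-1$. These times contribute at most $f_++CT(s_{j_0},0)\le C$.
\end{itemize}
Hence $q|W-T|\le Cq|d-1|\le\eta$ if $\eps$ is small, with $C$ independent of $j$. This proves \eqref{4.8}, which gives $\liminf R(t)/t\ge1/\tau_1$. The proof of Theorem \ref{T2} is complete.

\end{document}
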